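\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumitem,hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\runinhead}[1]{\par\smallskip\noindent{\small\scshape #1}\enspace}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The Size of the Euler Singular Set Below the $C^{1,\frac13}$ Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how large the singular set of a three-dimensional axisymmetric no-swirl Euler flow with $C^{1,\alpha}$ velocity can be, for every $0<\alpha<\frac13$. At the first blowup time the velocity has a uniform limit. The points where this limit is not Lipschitz lie on the symmetry axis and form a set of Hausdorff dimension at most $\frac{1-3\alpha}{1-\alpha}$. Our main result is that this bound is sharp: every smaller dimension is attained. In particular, classical solutions of the unforced Euler equations in $\R^3$ can blow up simultaneously at all points of a Cantor set of positive dimension, and nowhere else. The data have finite energy and compactly supported vorticity of one sign. The solution is built backward in time from a Cantor tree of Hill vortices. Each vortex is controlled by a quantitative rearrangement inequality, and the positions of the vortices are selected by a degree argument.
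\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Euler equations in $\R^3$,
\begin{equation}\label{eq:euler}
\p_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \nabla\cdot u=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
A datum in $C^{1,\alpha}\cap L^2$ generates a unique classical solution on a maximal interval $[0,T^*)$; see \cite{MB}. It is now known that $T^*$ can be finite. The next question in a regularity theory is how large the set of singular points can be. We answer it for axisymmetric flows without swirl.

\subsection{Axisymmetric no-swirl flows and the threshold}
In this class $\nabla\times u=r\xi\,e_\theta$, and the scalar $\xi$ is transported. Smooth solutions are global \cite{UY}. For compactly supported vorticity, so are $C^{1,\alpha}$ solutions with $\alpha>\frac13$ \cite{SR,Danchin} and with $\alpha=\frac13$ \cite{SWZ}. When $\alpha<\frac13$, the unboundedness of $\xi$ near the axis is strong enough to produce singularities.

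\subsection{Earlier blowup results}
Elgindi \cite{Elgindi} proved blowup for small $\alpha$; see also \cite{EGM} and the multiscale construction of C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}. The whole range $\alpha<\frac13$ is treated by Shkoller \cite{Shkoller}, with a Lagrangian method, and by Chen \cite{Chen} and Shao, Wei, Zhang and Zhang \cite{SWZZ}, with self-similar profiles. Bang and Cheskidov \cite{BC} found a single singular solution whose datum lies in all of these spaces. Each of these constructions produces a singularity at one point of the axis.

Outside the no-swirl class, blowup from smooth data was obtained by Chen and Hou in a cylinder \cite{CH}, by OpenAI in $\R^3$ (see the exposition \cite{Zheng}), and by Alp\"oge, Buckmaster and Coiculescu on the torus \cite{ABC}. For axisymmetric flows with swirl see also \cite{Swirl1,Swirl2}. A singularity of an axisymmetric flow away from the axis fills a circle by symmetry.

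\subsection{The size of the singular set}
For the Navier--Stokes equations, the singular set is bounded in size by the theorem of Caffarelli, Kohn and Nirenberg \cite{CKN}. Scheffer \cite{Scheffer} showed that their bound is optimal for solutions of the Navier--Stokes \emph{inequality}, by constructing singularities on Cantor sets. We prove an upper bound and its optimality for solutions of \eqref{eq:euler} itself. To our knowledge, no classical solution of \eqref{eq:euler} was previously known to have a first-time singular set of non-integer dimension. The critical dimension is
\[
d(\alpha):=\frac{1-3\alpha}{1-\alpha}.
\]
It decreases from $1$ to $0$ as $\alpha$ increases from $0$ to $\frac13$, so the known threshold is the exponent at which the dimension vanishes.

\subsection{Key ideas}
We run time backward from the singularity.

\runinhead{(i) Stretching fixes the dimension.}
This paragraph is heuristic. Place on the axis a tree of vortices, with $K^j$ vortices of size $\beta^{-j}$ in generation $j$. Suppose that each vortex stretches the segment containing its descendants by a factor $\lambda$, and so contracts them radially by $\lambda^{-1/2}$. This is the hyperbolic map, with clock $J=\lambda^{1/2}$, that organizes \cite{Shkoller}. Generation $j$ then ends with $C^\alpha$ norm about $(\beta^{\alpha}\lambda^{-(1-\alpha)/2})^j$. The stretched segment must not outgrow the parent, so $K\lambda\lesssim\beta$. Together the two constraints give $\log K/\log\beta\le d(\alpha)$. To approach equality, we can afford to lose only a factor $\lambda^{o(1)}$ in each generation.

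\runinhead{(ii) Hill's vortex as the driver.}
Stretching by $\lambda$ takes $\log\lambda$ turnover times, and a Gronwall estimate over that time loses a power of $\lambda$. We use instead the rear stagnation point of Hill's spherical vortex. After the lift to $\R^5$ \cite{Ni,AF}, this vortex is a ball that maximizes the Coulomb energy. Its variational stability, proved by Choi \cite{Choi}, does not deteriorate in time. We use a quantitative form of it, which follows from an inequality of Frank and Lieb \cite{FL}.

\runinhead{(iii) A screen against the parent's strain.}
The parent eventually destroys each vortex. The debris could then undo the stretching that the vortex has performed. We place between parent and child a small \emph{screen}, which cancels the parent's strain to high order at the initial time. The screen is made of many weak rings on separated scales, whose strains add as in \cite{KJ,CMZ}. The vortex finishes its work and moves away before the screen fails. A monotonicity formula for vorticity of one sign then keeps it away.

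\runinhead{(iv) Shooting.}
Prescribing the configuration at the singular time, as in \cite{CMZ}, makes all branches blow up simultaneously. The rear stagnation point is unstable, so we shift each vortex by a parameter. We choose all the parameters at once by Brouwer's theorem, in the manner of \cite{CMM}.

\subsection{Main results}
Let $\mathcal X_\alpha$ be the set of axisymmetric no-swirl divergence-free fields in $C^{1,\alpha}(\R^3)\cap L^2(\R^3)$ with compactly supported vorticity.

\begin{theorem}[Partial regularity]\label{thm:upper}
Let $0<\alpha<\frac13$ and $u_0\in\mathcal X_\alpha$, and suppose that $T^*<\infty$. Then $u(\cdot,t)$ converges uniformly to a field $u^*$ as $t\uparrow T^*$. The singular set
\[
\Sigma(u_0):=\Big\{x\in\R^3:\ \limsup_{y\to x}\frac{|u^*(y)-u^*(x)|}{|y-x|}=\infty\Big\}
\]
is contained in the symmetry axis, and $\dim_H\Sigma(u_0)\le d(\alpha)$.
\end{theorem}

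\begin{theorem}[Blowup on a prescribed Cantor set]\label{thm:main}
Let $0<\alpha<\frac13$ and $0\le\kappa<d(\alpha)$. There is a self-similar Cantor set $\mathcal C$ on the axis, with $\dim_H\mathcal C>\kappa$, that has the following property. For every nonempty closed set $E\subset\mathcal C$ there is $u_0\in\mathcal X_\alpha$, with vorticity of one sign, such that
\[
T^*<\infty\qquad\text{and}\qquad\Sigma(u_0)=E .
\]
Moreover, $u^*$ is smooth outside $E$, and $\nabla u$ remains bounded as $t\uparrow T^*$ near every point outside $E$.
\end{theorem}

A self-similar Cantor set contains closed subsets of every smaller dimension: set the digits equal to zero outside a set of generations of suitable density. We therefore obtain the following.

\begin{corollary}[The sharp dimension]
For $0<\alpha<\frac13$, the supremum of $\dim_H\Sigma(u_0)$ over all $u_0\in\mathcal X_\alpha$ with $T^*<\infty$ equals $d(\alpha)$. Every value in $[0,d(\alpha))$ is attained.
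\end{corollary}

We do not decide whether $d(\alpha)$ itself is attained, and we make no claim about stability. Theorem~\ref{thm:upper} bounds $\Sigma(u_0)$, and not its closure or the set where $\nabla u$ is locally unbounded. For the solutions of Theorem~\ref{thm:main} these three sets coincide.

Theorem~\ref{thm:upper} is elementary and is proved in Section~\ref{sec:upper}. Sections~\ref{sec:model}--\ref{sec:completion} prove Theorem~\ref{thm:main}. The proof uses none of the blowup results cited above.

\section{The No-Swirl Setting and the Lift to Five Dimensions}

We write $x=(r,z)$ and $\D x=(-\frac r2,z)$. The symbol $dx$ denotes Lebesgue measure on $\R^3$. We also regard a function $\xi(r,z)$ as a function on $\R^5=\R^4\times\R$, and set
\begin{equation}\label{eq:BS}
\phi[\xi](x)=\frac1{8\pi^2}\int_{\R^5}\frac{\xi(y)}{|x-y|^3}\,dy,\qquad
u[\xi]=(u_r,u_z)=\big(-r\p_z\phi,\ 2\phi+r\p_r\phi\big).
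\end{equation}
Then $\nabla\times u[\xi]=r\xi e_\theta$, and \eqref{eq:euler} is equivalent to
\begin{equation}\label{eq:transport}
\p_t\xi+u[\xi]\cdot\nabla\xi=0 .
\end{equation}
Data in $C_c^\infty(\{r>0\})$ give global smooth solutions, which depend continuously on the data \cite{UY,MB}. If $\xi(s)$ is a solution, so is $-\xi(T-t)$. The impulse and the energy are, up to constants,
\[
P[\xi]=\int_{\R^5}|\xi|=\pi\int r^2|\xi|\,dx,\qquad \En[\xi]=\int_{\R^5}\xi\,\phi[\xi]=\pi\int|u[\xi]|^2dx .
\]
In the meridional plane, \eqref{eq:BS} gives
\begin{equation}\label{eq:grad}
\frac{u_r}{r}=-\p_z\phi,\qquad \nabla u=2\,\p_z\phi\;\D+O\big(|\p_r\phi|+r|\nabla^2\phi|\big).
\end{equation}
Also, if $|\nabla\phi-(0,\frac a2)|\le\delta$ in a ball centered at a point $x_0$ of the axis, then in that ball
\begin{equation}\label{eq:taylor}
|u(x)-u(x_0)-a\D(x-x_0)|\lesssim\delta|x-x_0|,\qquad |u_r+\tfrac a2r|\le\delta r .
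\end{equation}

\begin{lemma}[Potential estimates]\label{lem:pot}
Let $|\xi|\le h$, and write $\phi=\phi[\xi]$ and $u=u[\xi]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item With $L=(P[\xi]/h)^{1/5}$, we have $|\nabla\phi|\lesssim hL$, $|u|\lesssim hL^2$ and $[\nabla\phi]_{C^{1/2}}\lesssim hL^{1/2}$. At distance $d$ from $\supp\xi$, we have $|\nabla^j\phi|\lesssim P[\xi]d^{-3-j}$ for $j\le2$.
\item On the axis, $|\phi|\lesssim h^{1/3}\|\xi\|_{L^1(\R^3)}^{2/3}$ and $|\nabla\phi|\lesssim h^{2/3}\|\xi\|_{L^1(\R^3)}^{1/3}$.
\item If $\supp\xi\subset\{r\le\rho\}$, then $|\nabla\phi|\lesssim h\rho$, $|u|\lesssim h\rho^2$ and
\[
r|\nabla^2\phi|\lesssim h\min\{r,\rho\}\log\big(e+\rho\|\nabla\xi\|_{L^\infty}/h\big).
\]
At distance $d$ from $\supp\xi$ we have $|\nabla^2\phi|\lesssim h\log(e+\rho/d)$. If $d\ge\rho$, we also have $|\nabla\phi|+r|\nabla^2\phi|\lesssim h\rho^4d^{-3}$.
\end{enumerate}
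\end{lemma}

\begin{proof}
The bounds on $\phi$ and its derivatives in (a) follow by splitting \eqref{eq:BS} into dyadic shells. It remains to bound $r|\nabla\phi|$ when $r>L$. By rotational symmetry in $\R^4$, a ball of radius $d\le r$ about $x$ carries mass $\lesssim\min\{hd^5,P(d/r)^3\}$. Hence $r|\nabla\phi|\lesssim(hP/r)^{1/2}+Pr^{-3}\lesssim hL^2$.

For (b), place the point at the origin. Then $|\phi|\lesssim\int|\xi||x|^{-1}dx$ and $|\nabla\phi|\lesssim\int|\xi||x|^{-2}dx$.

For (c), integrating first in $z$ gives $|\phi|\lesssim h\rho^2$ and $|\nabla\phi|\lesssim h\min\{\rho,\rho^4r^{-3}\}$. For $d\ge\rho$, the part of the cylinder at distance between $d$ and $2d$ from $x$ has volume $\lesssim\rho^4d$. This gives the far-field bounds, since $r\le\rho+\operatorname{dist}(x,\supp\xi)$. The distances below $\rho$ give the usual logarithmic bounds for a Calder\'on--Zygmund kernel.
\end{proof}

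We normalize Hill's vortex as $H=\frac52\mathbf 1_{\{|x|<1\}}$. It translates along the axis with speed $\frac13$. Its velocity on the axis is
\begin{equation}\label{eq:U}
U(z)=\tfrac56-\tfrac12z^2\quad(|z|\le1),\qquad U(z)=\tfrac13|z|^{-3}\quad(|z|\ge1).
\end{equation}
At the rear point, $U(-1)=\frac13$ and $U'(-1)=1$. We use the following case of the main inequality for Riesz kernels in \cite{FL}.

\begin{theorem}[Frank--Lieb]\label{thm:FL}
Let $0\le\varrho\le1$ on $\R^5$, and let $B$ be a ball with $|B|=\int\varrho\in(0,\infty)$. Then
\[
\iint\frac{\mathbf 1_B(x)\mathbf 1_B(y)-\varrho(x)\varrho(y)}{|x-y|^3}\,dx\,dy\ \ge\ c\,|B|^{-3/5}\inf_{p\in\R^5}\|\varrho-\mathbf 1_{B+p}\|_{L^1(\R^5)}^2
\]
with an absolute constant $c>0$.
\end{theorem}

\section{Partial Regularity}\label{sec:upper}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The initial vorticity vanishes on the axis, so $|\xi_0|\le Cr^{\alpha-1}$. Hence $\xi_0\in L^1\cap L^q(\R^3)$ for $2<q<\frac2{1-\alpha}$, and these norms are conserved.

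\runinhead{Step 1: The terminal velocity.}
By axisymmetry, a ball $B(x,d)\subset\R^3$ carries a fraction $\lesssim d/(r+d)$ of $\int|\xi|^q$. H\"older's inequality gives
\begin{equation}\label{eq:morrey}
\int_{B(x,d)}|\nabla\times u|\lesssim(r+d)^{1-1/q}\,d^{3-2/q}\,\|\xi\|_{L^q}.
\end{equation}
Summing over dyadic $d$ in the Biot--Savart law, we get $|u(x,t)|\le C(1+r)$. The support of $\xi$ therefore stays in a fixed ball for $t<T^*$. Then \eqref{eq:morrey} bounds $u(\cdot,t)$ uniformly in $C^{1-2/q}$, and $u$ decays uniformly at infinity. Since $\p_t\xi=-\nabla\cdot(u\xi)$, the function $\xi(t)$ converges weakly in $L^q$ to some $\xi^*$. Hence $u(t)\to u^*=u[\xi^*]$ uniformly.

\runinhead{Step 2: Points off the axis.}
Let $B$ be a ball of radius $\rho$ such that $5B$ misses the axis. Choose $t_0$ with $\|u\|_{L^\infty}(T^*-t_0)<\rho$. Since $\xi(t_0)$ is H\"older continuous on $4B$, the function $\xi(t)$ is uniformly bounded on $3B$ for $t\ge t_0$. So $u(t)$ is uniformly log-Lipschitz on $2B$. The backward flow from $B$ to time $t_0$ is then uniformly H\"older continuous, and so is $\xi(t)$ on $B$. Thus $u^*$ is $C^1$ in $B$.

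\runinhead{Step 3: Points on the axis.}
Fix a small $\gamma>0$. Outside a set of $\mathcal H^{3-q+q\gamma}$ measure zero, a point $x_0$ satisfies
\[
\|\xi^*\|_{L^q(B(x_0,\rho))}\le C(x_0)\rho^{3/q-1+\gamma}\qquad(0<\rho\le1);
\]
see \cite[Section 2.4]{EG}. Let $x_0$ be such a point of the axis, and let $|x-x_0|=d$ be small. By \eqref{eq:morrey}, the part of $\xi^*$ in $B(x_0,2d)$ induces a velocity $O(d^{1+\gamma})$ at $x$ and at $x_0$. The remaining part induces a field whose gradient in $B(x_0,d)$ is at most
\[
C\int_{|y-x_0|>2d}|\xi^*||y-x_0|^{-2}dy\le C+C\sum_{\rho=2^{-i}\le1}\rho^\gamma\le C .
\]
So $x_0\notin\Sigma(u_0)$. Now let $\gamma\downarrow0$ and $q\uparrow\frac2{1-\alpha}$, and note that $3-\frac2{1-\alpha}=d(\alpha)$.
\end{proof}

\section{A Model Equation and the Screen}\label{sec:model}

\subsection{One piece of vorticity in an external strain}
We will follow each piece of vorticity in a frame attached to a particle on the axis. After rescaling, the piece is a smooth function $f\ge0$, compactly supported in $\{r>0\}$, which solves
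\begin{equation}\label{eq:model}
\p_\tau f+\big(u[f]-u[f](0)+a(\tau)\D x+w\big)\cdot\nabla f=0 .
\end{equation}
Here $w$ is a smooth axisymmetric divergence-free error. We write
\[
A(\tau)=\int_0^\tau a,\qquad b(\tau)=2\p_z\phi[f](0,\tau)=\int f\,k\,dx,\qquad k(x)=\frac{3}{4\pi}\frac{r^2z}{|x|^5}.
\]
Thus $b$ is the axial strain that $f$ induces at the origin.

The field $u[f]$ and uniform translations preserve $P$ and $\En$. It follows that
\begin{equation}\label{eq:PE}
P'=-aP+2\pi\int f\,r\,w_r\,dx,\qquad |\En'|\lesssim|a|\,\En+\|u[f]\|_{L^\infty}\int r f|w|\,dx .
\end{equation}
For the second formula we used $|\nabla(r^2\phi)|=r|u[f]|$. We also used that the linear field contributes $2a\int_{\R^5}f(\D x\cdot\nabla\phi-\phi)$, which is $O(|a|\En)$ after symmetrizing the double integral.

Finally, let $u=u[f]$ and let $\gamma=\gamma(z)$ be smooth and bounded, with bounded derivative. Writing $rf=\p_zu_r-\p_ru_z$ and integrating by parts, we find
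\begin{equation}\label{eq:mono}
\frac1{2\pi}\int f\gamma\,u_z\,dx=\frac12\int\gamma\,u_z(0,z)^2dz+\iint\gamma\,\frac{u_r^2}{r}\,dr\,dz-\iint\gamma'u_ru_z\,dr\,dz .
\end{equation}

\subsection{Cancelling a uniform strain to high order}

\begin{proposition}[The screen]\label{prop:screen}
There are a nonnegative $g\in C_c^\infty(\{r>0\})$ and constants $\tau_0\in(0,1]$ and $C$ with the following property. For every $\delta>0$ there is $\eta>0$ such that, if $f$ solves \eqref{eq:model} on $[0,\tau^*]\subset[0,\tau_0]$ with $f(0)=g$, $|a-1|\le\eta$, and $|w|\le\eta$ on $\{|x|\le C\}$, then
\[
|a(\tau)+b(\tau)|\le C\tau^{36}+\delta\qquad(0\le\tau\le\tau^*).
\]
\end{proposition}

\begin{proof}
Let $\mathcal J$ be the space of polynomials in $\tau$ modulo $\tau^{36}$. Take $w=0$ and $f(0)=g\in C_c^\infty(\{r>0\})$. Then \eqref{eq:model} determines the Taylor coefficients of $f$ at $\tau=0$ recursively from $g$ and $a\in\mathcal J$, and they are smooth and supported in $\supp g$. Let $\mathcal B(g,a)\in\mathcal J$ be the resulting Taylor polynomial of $b$. We first find $g\ge0$ with $1+\mathcal B(g,1)=0$.

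\runinhead{Step 1: Weak rings.}
The map $\mu\mapsto\mathcal B(\mu g,a)$ is polynomial, and
\begin{equation}\label{eq:weak}
\mathcal B(\mu g,a)=\mu F_g(A)+O(\mu^2),\qquad F_g(A):=\int g(x)\,k(e^{A\D}x)\,dx .
\end{equation}
The functionals $g\mapsto F_g^{(j)}(0)$, $0\le j<36$, are linearly independent. Otherwise the function
\[
A\mapsto k(e^{A\D}x)=\tfrac3{4\pi}r^2z\,(r^2e^{-A}+z^2e^{2A})^{-5/2}
\]
would solve a nontrivial linear ODE with constant coefficients. This is impossible when $rz\ne0$, because the function is nonzero and tends to zero at both ends of $\R$.

Functions that are even in $z$ have $F_g=0$, so we may add a large even function to obtain positivity. Hence, for $c\in\R^{36}$ near $c^*=(-1,0,\dots,0)$, there are nonnegative functions $g_c\in C_c^\infty(\{r>0\})$, affine in $c$, with $F_{g_c}(A)=\sum_{j<36}c_jA^j+O(A^{36})$.

\runinhead{Step 2: Separated scales.}
As $\rho\downarrow0$,
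\begin{equation}\label{eq:compose}
\mathcal B\big(g_1+\rho^{-1}g_2(\cdot/\rho),\,a\big)\longrightarrow\mathcal B(g_1,a)+\mathcal B\big(g_2,\,a+\mathcal B(g_1,a)\big).
\end{equation}
To see this, rescale the inner piece to unit size and use induction on the order of the Taylor coefficient. Each coefficient of the inner piece induces a velocity that tends to zero at the origin, and in $C^\infty$ on $\supp g_1$. Each coefficient of the outer piece induces a velocity that is smooth near the origin. After we subtract its value at the origin and rescale, it converges in $C^\infty$ on $\supp g_2$ to its linear part, which is its axial strain times $\D x$. The convergence in \eqref{eq:compose} is uniform on bounded finite-dimensional families.

\runinhead{Step 3: A degree argument.}
Superpose $m$ copies of $g_c/m$ on rapidly decreasing scales. Let $a_i\in\mathcal J$ be $1$ plus the strain of the first $i$ copies. By \eqref{eq:weak} and \eqref{eq:compose}, the scales can be chosen independently of $c$ so that
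\[
a_{i+1}=a_i+\frac1m\sum_{j<36}c_j\Big(\int_0^\tau a_i\Big)^j+O(m^{-2}),\qquad a_0=1 .
\]
As $m\to\infty$, $a_m$ converges, uniformly for $c$ near $c^*$, to the value $\Psi(c)$ at $\varkappa=1$ of the solution of the ODE
\[
\frac{da}{d\varkappa}=\sum_{j<36}c_j\Big(\int_0^\tau a\Big)^j,\qquad a|_{\varkappa=0}=1,
\]
in $\mathcal J$. For $c=c^*$ the solution is $a=1-\varkappa$. Hence $\Psi(c^*)=0$ and $\p_{c_j}\Psi(c^*)=\tau^j/(j+1)$, so $D\Psi(c^*)$ is invertible. By Brouwer's theorem, $a_m=0$ for some large $m$ and some $c$ near $c^*$. This defines $g$.

\runinhead{Step 4: Perturbations.}
Let $f^*$ be the local smooth solution of \eqref{eq:model} with $a=1$, $w=0$ and datum $g$. It exists by the particle-trajectory method \cite[Chapter 4]{MB}, and $1+b^*=O(\tau^{36})$. For small $\tau_0$ and $\eta\le1$, the supports of $f$ and $f^*$ stay in a fixed ball $B$.

The difference $f-f^*$ is transported by a divergence-free field. Its source is $\nabla f^*$ multiplied by the difference of the two velocities. That difference is $O(\|f-f^*\|_{L^2}+\eta)$ in $L^2(B)$; for its constant part we use $|u[f-f^*](0)|\lesssim\int|f-f^*||x|^{-1}dx$. Gronwall's inequality gives $\|f-f^*\|_{L^2}\lesssim\eta$. Lemma~\ref{lem:pot}(b) then gives $|b-b^*|\lesssim\eta^{1/3}$.
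\end{proof}

\section{A Cantor Tree of Terminal Data}

\subsection{Order of the parameters}\label{sec:order}
We make the following choices, in this order.
\begin{enumerate}
\item We fix the screen $g$, the number $M=50$, and constants $C_0,C_1,M_1$. These constants depend only on $g$ and are specified after Lemma~\ref{lem:sleep}.
\item Given $\alpha$ and $\kappa<d(\alpha)$, we fix $\kappa_0>0$ and $0<\eps<\frac1{100}$ with
\begin{equation}\label{eq:budget}
\frac{\kappa_0}{\kappa_0+1+9\eps}>\kappa,\qquad \alpha(\kappa_0+1+9\eps)<\frac{1-\alpha}2-\eps .
\end{equation}
This is possible with $\kappa_0$ slightly below $\frac{1-3\alpha}{2\alpha}$.
\item We take $\eta_1$ small in terms of $\eps$, then $\vartheta\le\tau_0$ small in terms of $\eta_1$, and then $\eta_0<\eta_1$ small in terms of $\vartheta$.
\item We take $\lambda$ large, and set
\[
T=\log\lambda,\qquad\sigma=2T/\vartheta,\qquad R=\sigma^{M_1},\qquad K=\lfloor\lambda^{\kappa_0}\rfloor,\qquad\beta=K\lambda^{1+9\eps}.
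\]
\end{enumerate}
From now on, $C$ and $\lesssim$ depend only on the choices in (1). Exponents $c>0$ may depend on $\eps$, and $o(1)$ refers to $\lambda\to\infty$. All bounds are uniform in the tree, in its depth and in the shifts defined below. Every fixed power of $\sigma$ is eventually smaller than every positive power of $\lambda$.

We also fix a smooth function $H^\lambda$, even in $z$ and supported in $\{r\ge1/T\}$. We require that $0\le H^\lambda\le H$, and that $H^\lambda\to H$ in $L^1$ as $\lambda\to\infty$.

\subsection{The tree}
The Cantor set is
\[
\mathcal C=\Big\{\lambda^\eps\sum_{l\ge1}i_l\beta^{-l}:\ i_l\in\{0,\dots,K-1\}\Big\},
\]
viewed as a subset of the axis. Its dimension is $\log K/\log\beta$, which exceeds $\kappa$ by \eqref{eq:budget}.

Fix a nonempty closed set $E\subset\mathcal C$ and a depth $n$. Consider the words $(i_1,\dots,i_j)$, $0\le j<n$, that begin the digit sequence of some point of $E$. Each such word gives two \emph{nodes}: a \emph{vortex} at level $2j$ and a \emph{screen} at level $2j+1$. Both have the \emph{anchor} $z_v=\lambda^\eps\sum_{l\le j}i_l\beta^{-l}$. The screen is the only child of the vortex. The children of the screen are the vortices whose words extend the given word by one digit.

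Level $k$ has size $L_k$, rate $S_k$ and height $h_k$, where
\[
L_{2j}=\beta^{-j},\qquad L_{2j+1}=\lambda^{-1-6\eps}\beta^{-j},\qquad S_{2j}=S_{2j+1}=\sigma^j,\qquad h_k=S_k/L_k .
\]
In particular $L_{k+1}\le\lambda^{-3\eps}L_k$. A node $v$ at level $k$ carries the datum
\[
\xi_v(0)=h_k\,f^0_v\Big(\frac r{L_k},\frac{z-z_v}{L_k}\Big),\qquad
f_v^0=\begin{cases}H^\lambda(r,z-1-y_v)&\text{if $v$ is a vortex},\\ g&\text{if $v$ is a screen}.\end{cases}
\]
The \emph{shifts} $y_v\in[-\eta_0,\eta_0]$ are free parameters.

The anchors at level $k$ are $\lambda^\eps L_k$-separated. The anchors and supports of all descendants of $v$ lie within distance
\begin{equation}\label{eq:initial}
C\lambda^{-1-6\eps}L_k\quad\text{(for a vortex)},\qquad C\lambda^{-2\eps}L_k\quad\text{(for a screen)}
\end{equation}
of $z_v$.

Let $\xi(s)$, $0\le s\le T$, be the smooth solution of \eqref{eq:transport} with datum $\sum_v\xi_v(0)$. The variable $s$ will be the time remaining before blowup. Let $\xi_v(s)$ and $Z_v(s)$ be the transports of $\xi_v(0)$ and $z_v$ by its flow. Let $\xi_k$ be the sum of the $\xi_v$ at level $k$. These summands have disjoint supports, so $0\le\xi_k\lesssim h_k$.

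The \emph{variables of $v$} are
\[
\tau=S_ks,\qquad f_v(\tau,r,z)=h_k^{-1}\xi_v\big(s,\,L_kr,\,Z_v(s)+L_kz\big).
\]
We write $b_v$ for the strain of $f_v$ at the origin. If $v_0,\dots,v_{k-1}$ are the ancestors of $v$, then $f_v$ solves \eqref{eq:model} with
\begin{equation}\label{eq:av}
a_v=S_k^{-1}\sum_{i<k}S_i\,b_{v_i},
\end{equation}
where all strains are evaluated at the same time $s$. The rest of the velocity is placed in $w$.

Finally, set $\theta_j=M\sigma^{-j}\log\sigma$ for $j\ge-1$. The nodes at levels $2j+1$ and $2j+2$ are \emph{awake} for $s\le\theta_j$ and \emph{asleep} afterwards. The root vortex is awake on all of $[0,T]\subset[0,\theta_{-1}]$. In its own variables, a screen is awake for $\tau\le M\log\sigma$ and a vortex for $\tau\le M\sigma\log\sigma$. If a node is awake, so are all nodes at lower levels.

\section{The Motion of a Single Node}

\begin{definition}[Admissible motion]\label{def:motion}
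Put $\varsigma=1$ for a screen and $\varsigma=\sigma$ for a vortex. A solution of \eqref{eq:model} with datum $f^0_v$, on an interval $[0,\tau^*]\subset[0,M\varsigma\log\sigma]$, is \emph{admissible} if
\begin{gather*}
\supp f\subset\{|x|\le R\},\qquad |w|\le\lambda^{-\eps/3}\ \text{ on }\{|x|\le R\},\\
|a|\le\frac{C_0}\varsigma,\qquad A(\tau)-A(\tau')\ge\frac{\tau-\tau'}{2\varsigma}-C_0\quad(\tau'\le\tau).
\end{gather*}
For a screen we require $\frac12\le a\le2$, so that $C_0$ may be replaced by $2$. For a vortex we also require $\int_0^{\min\{2T,\tau^*\}}|a|\le\vartheta^{36}$.
\end{definition}

\subsection{Falling asleep}

\begin{lemma}\label{lem:sleep}
An admissible motion satisfies
\[
P\le Ce^{-\tau/(2\varsigma)}+\lambda^{-c},\qquad|b|\le Ce^{-\tau/(10\varsigma)}+\lambda^{-c},\qquad\supp f\subset\{|x|\le\sigma^C\}.
\]
If $\tau^*=M\varsigma\log\sigma$, then $\supp f(\tau^*)\subset\{r\le C\sigma^{-9}\}$. Here $C$ depends only on $g$ for a screen, and only on $C_0$ for a vortex.
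\end{lemma}

\begin{proof}
The bound on $P$ follows from \eqref{eq:PE}. Lemma~\ref{lem:pot}(a) then gives the bound on $b$, together with $|u[f]|\lesssim e^{-\tau/(5\varsigma)}+\lambda^{-c}$. Along a trajectory in the support,
\[
|x|'\le|a||x|+C,\qquad r'\le-\tfrac a2r+Ce^{-\tau/(5\varsigma)}+\lambda^{-c}.
\]
Since $\int|a|\le C_0M\log\sigma$, the first inequality gives $|x|\le\sigma^C$. The second gives $r\lesssim\varsigma e^{-\tau/(5\varsigma)}+\lambda^{-c}$, and $M=50$.
\end{proof}

We can now complete choice (1) of Section~\ref{sec:order}. Using the lemma for screens, we fix $C_0\ge2$ so that every admissible screen has $|a+b|\le C_0$ and $\int|b|\le C_0$. We then fix $C_1$ and $M_1$ so that every admissible motion has $P\le C_1/2$ and $\supp f\subset\{|x|\le R/2\}$.

\subsection{Trapping, release and departure}
For $0\le\tau\le T$, we define two barriers:
\[
y_+(\tau)=\min\{\eta_0e^{\tau/2},\eta_1\},\qquad
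y_-(\tau)=\begin{cases}-y_+(\tau),&\tau\le T-1,\\ -\eta_1+\frac32\eta_1(\tau-T+1),&\tau\ge T-1.\end{cases}
\]
Fix $\chi\in C_c^\infty$, odd in $z$, with $\chi=z$ for $|x|\le3$.

\begin{lemma}[The vortex]\label{lem:vortex}
Let $f$ be an admissible motion of a vortex with shift $y_v$. For $\tau\le\min\{2T,\tau^*\}$, the equation $\int f\,\chi(r,z-\zeta)\,dx=0$ has a nondegenerate $C^1$ branch of solutions $\zeta(\tau)$ with $\zeta(0)=1+y_v$. Put $y=\zeta-1$, and suppose that $y_-\le y\le y_+$ for $\tau\le\min\{T,\tau^*\}$. Then the following hold on $[0,\tau^*]$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $\tau<T$. If $y=y_+$ then $y'>y_+'$, and if $y=y_-$ then $y'<y_-'$. At corners of the barriers we use right derivatives.
\item $|b-1|\le C\eta_0+o(1)$ for $\tau\le1$, and $|b-1|\le\eps/4$ for $\tau\le T$.
\item If $\tau^*\ge T$, then $\int_T^{\tau^*}|b|\le\eps T/4$.
\end{enumerate}
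\end{lemma}

\begin{proof}
\runinhead{Step 1: The vortex stays close to a ball.}
Let $\tau\le2T$. By \eqref{eq:PE}, $P[f]$ and $\En[f]$ differ from $P[H]$ and $\En[H]$ by $O(\delta)$, where $\delta=\int_0^\tau|a|+o(1)$. Theorem~\ref{thm:FL}, applied to $\frac25f$, gives a translate $H_p$ of $H$ with
\[
\|f-H_p\|_{L^1(\R^5)}\lesssim\delta^{1/2}.
\]
Since $f$ is invariant under reflection through the axis, the center $p$ is within $O(\delta^{1/2})$ of the axis. We may therefore take $p$ on the axis.

Inside the ball we have $f\le H_p$. Splitting at $r=\delta^{1/8}$ shows that the integral of $H_p-f$ over the ball in $\R^3$ is $O(\delta^{1/4})$. Moreover $\int f\,dx\le\int H\,dx$, so the mass of $f$ outside the ball is no larger. Thus
\begin{equation}\label{eq:close}
\|f-H_p\|_{L^1(\R^3)}\lesssim\delta^{1/4}.
\end{equation}
Put $e_1=\delta^{1/12}$. By Lemma~\ref{lem:pot}(a) and (b), $u[f-H_p]=O(e_1)$ everywhere, and $b=U'(-p)+O(e_1)$. We have $e_1\lesssim\vartheta^3$. Since $|a|\le C_0/\sigma$, we also have $e_1=o(1)$ on bounded time intervals.

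\runinhead{Step 2: The center.}
Let $m_H=\int H\,dx$. For $|\zeta-p|\le1$, the integral $\int f\chi(r,z-\zeta)\,dx$ equals $m_H(p-\zeta)+O(e_1)$, and its $\zeta$-derivative equals $-m_H+O(e_1)$. The implicit function theorem gives the branch $\zeta=p+O(e_1)$.

We differentiate the defining equation using \eqref{eq:model}. The mean of $u_z[H]$ over the ball is its speed $\frac13$, so
\begin{equation}\label{eq:center}
\zeta'=\tfrac13-U(-\zeta)+O(e_1)+O\Big(\frac{1+|\zeta|}{\sigma}\Big),\qquad b=U'(-\zeta)+O(e_1).
\end{equation}
While $y$ lies between the barriers, \eqref{eq:U} turns this into
\[
y'=y+O(y^2)+O(e_1)+o(1),\qquad b=1+O(|y|)+O(e_1).
\]
The second formula gives (b). The errors in the first are at most $y_+/4$: for $\tau\le2\log(\eta_1/\eta_0)$ because $e_1=o(1)$, and afterwards because $\vartheta^3\ll\eta_1$. Since $0\le y_+'\le y_+/2$, and $y_-'=\frac32\eta_1$ on $[T-1,T)$, we obtain (a).

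\runinhead{Step 3: Release.}
At $\tau=T$ we have $\zeta\ge1+\eta_1/2$. For such $\zeta$, $\frac13-U(-\zeta)\ge\eta_1/3$. For $\tau\le2T$ we have $|\zeta|\lesssim T$, so the errors in \eqref{eq:center} are $O(\vartheta)$. Hence $\zeta\ge1+\frac{\eta_1}4(\tau-T)$ on $[T,2T]$. Since $U'(-\zeta)=\zeta^{-4}$ there,
\begin{equation}\label{eq:release}
\int_T^{\min\{2T,\tau^*\}}|b|\le\frac C{\eta_1}+C\vartheta^3T .
\end{equation}
If $\tau^*\le2T$ the proof is complete. Otherwise $\zeta(2T)\ge d+1$, where $d:=\eta_1T/4$.

\runinhead{Step 4: The vorticity does not come back.}
For $\tau\ge2T$, put
\[
\tilde A=A-A(2T),\qquad q(\tau)=\int_{2T}^\tau e^{-\tilde A}\,u_z[f](0),\qquad \tilde z=e^{-\tilde A}z+q .
\]
Then $e^{-\tilde A}\lesssim e^{-(\tau-2T)/(2\sigma)}$, and $\tilde z'=e^{-\tilde A}(u_z[f]+w_z)$ along trajectories. Let $\Psi$ be nonincreasing, equal to $1$ below $d/2$ and to $0$ above $3d/4$, with $|\Psi^{(j)}|\lesssim d^{-j}$ for $j\le2$. Put $m(\tau)=\int f\,\Psi(\tilde z)\,dx$. By \eqref{eq:close}, $m(2T)\lesssim\vartheta^9$.

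Write $u=u[f]$. The identity \eqref{eq:mono} with $\gamma=1$ gives $\iint u_r^2r^{-1}dr\,dz\lesssim1$. Also $\iint u_z^2r\,dr\,dz\lesssim\En\lesssim P^{7/5}\lesssim1$. Hence $\iint|u_ru_z|\,dr\,dz\lesssim1$. We now apply \eqref{eq:mono} with $\gamma=\Psi'(\tilde z)\le0$. Its first two terms are nonpositive, so
\[
m'\le Ce^{-2\tilde A}d^{-2}+\lambda^{-c},\qquad m\le C\vartheta^9+C\sigma d^{-2}+o(1)\lesssim\vartheta^9 .
\]
As long as $q\le d/4$, the part of $f$ in $\{\tilde z\ge d/2\}$ lies at distance $\gtrsim d$ from the origin. The remaining part has mass at most $m$. Lemma~\ref{lem:pot} gives
\[
|u_z[f](0)|\lesssim\vartheta^6+d^{-3},\qquad|b|\lesssim\vartheta^3+d^{-4}.
\]
The first bound yields $q\lesssim\sigma\vartheta^6+o(1)\lesssim\vartheta^5T$, which is much smaller than $d$. So both bounds hold up to $\tau^*$. Combining the second with Lemma~\ref{lem:sleep},
\[
\int_{2T}^{\tau^*}|b|\lesssim\int_0^\infty\min\{\vartheta^3,e^{-\tau/(10\sigma)}\}\,d\tau+o(1)\lesssim\sigma\vartheta^3\log\frac1\vartheta\lesssim\vartheta T .
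\]
Together with \eqref{eq:release}, this proves (c).
\end{proof}

\section{Bootstrap Closure and Selection of the Shifts}

For each vortex $v$, we measure its position between the barriers by
\[
\pi_v=\frac{2y-y_+-y_-}{y_+-y_-}\quad(\tau\le T),\qquad \pi_v(\tau)=\pi_v(T)\,e^{\tau-T}\quad(\tau\ge T).
\]
The second formula is only a device for the degree argument. We work on a time interval on which all $|\pi_v|\le1$ and the following bootstrap assumptions hold.
\begin{enumerate}[label=(BA\arabic*)]
\item If $v$ is awake, then $\supp f_v\subset\{|x|\le R\}$ and $P[f_v]\le C_1$.
\item If $v$ is awake and at level $k$, then the anchors and supports of its descendants lie within $\lambda^{-\eps}L_k$ of $Z_v$. The anchors at level $k$ are $\lambda^{\eps/2}L_k$-separated.
\item Let a node at level $k$ fall asleep at time $\theta_m$, and let $s\in[\theta_i,\theta_{i-1}]$ with $i\le m$. Then its support lies in $\{r\le\sigma^{-8}\lambda^{-(m-i)/3}L_k\}$.
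\end{enumerate}
Here and below, time intervals are understood to be intersected with $[0,T]$. In particular, $\supp\xi_k\subset\{r\le RL_k\}$ at all times.

\subsection{Improvement of the bootstrap assumptions}

\begin{proposition}\label{prop:boot}
On such an interval, every node moves admissibly while it is awake, and \textup{(BA1)--(BA3)} hold with strict inequalities. In the setting of \textup{(BA3)}, the support lies in
\begin{equation}\label{eq:radius}
\{r\le C\sigma^{-9}\lambda^{-(1-\eps)(m-i)/2}L_k\}.
\end{equation}
\end{proposition}

\begin{proof}
\runinhead{Step 1: The external field.}
Let $v=v_k$ be awake at level $k$. Consider the ball of radius $RL_k$ about $Z_v$, and let $i\le k$. By (BA2), this ball lies within $RL_i$ of $Z_{v_i}$, and within $2\lambda^{-\eps}L_i$ of it if $i<k$.

We apply Lemma~\ref{lem:pot}(a). The nodes at level $i$ other than $v_i$ contribute at most $CS_i\sum_{l\ge1}(l\lambda^{\eps/2})^{-4}$ to $|\nabla\phi|$ in the ball. For $i<k$, the ancestor $v_i$ contributes $(0,\frac12S_ib_{v_i})+O(S_i\lambda^{-\eps/2})$ to $\nabla\phi$. So the potential $\tilde\phi$ of all nodes at levels $\le k$, other than $v$, satisfies
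\begin{equation}\label{eq:ext}
|\nabla\tilde\phi-(0,\tfrac12S_ka_v)|\lesssim S_k\lambda^{-\eps/2}
\end{equation}
in the ball. The same separation shows that $|\nabla\phi[\xi_i]|\lesssim S_i$ everywhere.

By Lemma~\ref{lem:pot}(c), the levels above $k$ induce a velocity $\lesssim\sigma R^2S_kL_{k+1}$. Using \eqref{eq:taylor}, in the variables of $v$ we have $w=w^1+w^2$ on $\{|x|\le R\}$, with
\begin{equation}\label{eq:w}
|w^1|\lesssim\lambda^{-\eps/2}|x|,\qquad|w^1_r|\lesssim\lambda^{-\eps/2}r,\qquad|w^2|\lesssim\sigma R^2L_{k+1}/L_k .
\end{equation}
In particular $|w|\le\lambda^{-\eps/3}$.

\runinhead{Step 2: Admissibility.}
We use induction on the level. The root has $a=0$ and $\tau\le T$, so it is admissible.

Let $v$ be a screen with parent $v'$. Then $a_v=b_{v'}+O(1/\sigma)$ by \eqref{eq:av} and (BA1). Since $M\log\sigma\le T$, Lemma~\ref{lem:vortex}(b) gives $\frac12\le a_v\le2$, and $|a_v-1|\le C\eta_0+o(1)$ for $\tau\le1$. So $v$ is admissible. By Proposition~\ref{prop:screen} and the choice of $\eta_0$,
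\begin{equation}\label{eq:screened}
|a_v+b_v|\lesssim\vartheta^{36}\qquad(\tau\le\vartheta).
\end{equation}

Let $v$ be a vortex with parent screen $v'$. Then \eqref{eq:av} reads
\[
a_v(\tau)=\sigma^{-1}(a_{v'}+b_{v'})(\tau/\sigma).
\]
The two conditions involving $C_0$ in Definition~\ref{def:motion} follow from the choice of $C_0$. Since $2T/\sigma=\vartheta$, \eqref{eq:screened} gives $\int_0^{2T}|a_v|\lesssim\vartheta^{37}$. So $v$ is admissible. Lemma~\ref{lem:sleep} now improves (BA1).

\runinhead{Step 3: The descendants stay close.}
Let $v$ be an awake vortex. By \eqref{eq:w} and the H\"older bound in Lemma~\ref{lem:pot}(a), a particle with $|x|\le\lambda^{-\eps}$ in the variables of $v$ obeys
\begin{equation}\label{eq:near}
\begin{aligned}
r'&=-\tfrac12(a+b)r+O(\lambda^{-\eps/2}r)+O(\sigma R^2\lambda^{-1-6\eps}),\\
z'&=(a+b)z+O(\lambda^{-\eps/2}|x|)+O(\sigma R^2\lambda^{-1-6\eps}).
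\end{aligned}
\end{equation}
By Lemma~\ref{lem:vortex}, over the waking period,
\begin{equation}\label{eq:integrals}
\int|a+b|\le\Big(1+\frac\eps2\Big)T+C\log\sigma,\qquad\int(a+b)_-\le\frac\eps4T+C\log\sigma .
\end{equation}
So \eqref{eq:initial} and Gronwall's inequality keep all descendants in $\{|x|\le\lambda^{-5\eps}\}$.

For an awake screen, we have simply
\begin{equation}\label{eq:nearscreen}
|x'|\le C|x|+C\sigma R^2\lambda^{-3\eps}\qquad(|x|\le R,\ \tau\le M\log\sigma).
\end{equation}
Its descendants therefore stay in $\{|x|\le\sigma^C\lambda^{-2\eps}\}$.

Let $\Delta L_k$ be the distance between two anchors at a vortex level $k$. The lower levels have total strain $O(S_k/\sigma)$, and the remaining levels have velocity $O(R^2S_kL_k)$. Hence $|\Delta'|\lesssim\Delta/\sigma+R^2$. It follows that $\Delta\ge\sigma^{-C}\lambda^\eps-\sigma^C\ge2\lambda^{\eps/2}$ throughout the waking period. The screens at level $k+1$ have the same anchors, a smaller size and a shorter waking period. This improves (BA2).

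\runinhead{Step 4: Sleeping nodes contract.}
Let $s\in[\theta_i,\theta_{i-1}]$. The awake levels are those with $k\le2i$. By (BA3) and Lemma~\ref{lem:pot}(c), the sleeping levels together contribute
\[
\lesssim\sum_{m\ge i}\sigma^{m+1}\sigma^{-8}\lambda^{-(m-i)/3}\lesssim\sigma^{i-7}
\]
to $|\nabla\phi|$. A sleeping node descends from a vortex $v$ at level $2i$, and it lies within $\lambda^{-\eps}L_{2i}$ of $Z_v$. On its support, \eqref{eq:ext} therefore gives
\begin{equation}\label{eq:sleepfield}
\nabla\phi[\xi]=\sigma^i\big[(0,\tfrac12(a_v+b_v))+O(\sigma^{-7})\big].
\end{equation}
In the time variable of $v$, the interval runs from $M\log\sigma$ to $M\sigma\log\sigma$. The error in \eqref{eq:sleepfield} has integral $o(1)$ over it.

By Lemma~\ref{lem:vortex}, the integral of $a_v+b_v$ from $M\log\sigma$ to $\tau$ is nonnegative. For $\tau\ge T$ it is at least $(1-\frac\eps2)T-C\log\sigma$. By \eqref{eq:grad}, the radius of a particle thus never exceeds twice its value at time $\theta_i$. Over the whole interval it is multiplied by at most $\lambda^{-(1-\eps)/2}$. Starting from the last assertion of Lemma~\ref{lem:sleep} at time $\theta_m$, we obtain \eqref{eq:radius}. This improves (BA3).
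\end{proof}

\subsection{The degree argument}

\begin{proposition}\label{prop:shoot}
For every depth $n$, the shifts can be chosen so that all $|\pi_v|\le1$ and \textup{(BA1)--(BA3)} hold on the whole interval $[0,T]$.
\end{proposition}

\begin{proof}
Let $\mathbf y=(y_v)$ range over the cube $[-\eta_0,\eta_0]^N$, where $N$ is the number of vortices. The bootstrap assumptions hold strictly at $s=0$, and $\pi_v(0)=y_v/\eta_0$. By Proposition~\ref{prop:boot} and continuity, the assumptions persist, and the $\pi_v$ remain defined, until the first time $s^*(\mathbf y)$ at which $\max_v|\pi_v|=1$. We put $s^*=T$ if there is no such time.

The functions $\pi_v$ are jointly continuous in $(s,\mathbf y)$ near this interval, by the implicit function theorem. If $|\pi_v(s^*)|=1$, then $|\pi_v|$ has a positive right derivative at $s^*$. This follows from Lemma~\ref{lem:vortex}(a) when $\tau<T$, and from the definition of $\pi_v$ when $\tau\ge T$. Hence $s^*$ is a continuous function of $\mathbf y$.

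The map $\mathbf y\mapsto(\pi_v(s^*(\mathbf y)))_v$ is therefore continuous, and it equals $\mathbf y/\eta_0$ on the boundary of the cube. By Brouwer's theorem it has a zero. At such a zero no $|\pi_v(s^*)|$ equals $1$, so $s^*=T$.
\end{proof}

\section{Euler Blowup on the Cantor Set}\label{sec:completion}

We fix the shifts given by Proposition~\ref{prop:shoot}. It remains to prove H\"older bounds that are independent of $n$. Constants denoted by $C_\lambda$ may depend on all the parameters, but not on $n$ or on the level.

\subsection{Separation of the supports}

\begin{lemma}\label{lem:sep}
While level $k$ is awake, $\supp\xi_k$ is at distance at least $\lambda^\eps L_{k+1}$ from $\supp\xi_{k'}$ for all $k'>k$.
\end{lemma}

\begin{proof}
By (BA1) and (BA2), it suffices to compare a node $v$ with its own descendants. We use the variables of $v$.

If $v$ is a screen, its particles start at distance $\gtrsim1$ from the origin. By \eqref{eq:nearscreen} they stay at distance at least $\sigma^{-C}$. The descendants lie in $\{|x|\le\lambda^{-\eps}\}$, and the claim follows.

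If $v$ is a vortex, its descendants lie in $\{r\le\lambda^{-1},\ |z|\le\lambda^{-5\eps}\}$. It suffices to show that no particle of $v$ ever has $r\le\lambda^{-3/4}$ and $|z|\le\lambda^{-3\eps}$. Trace such a particle backward, using \eqref{eq:near} and \eqref{eq:integrals}. At all earlier times,
\[
r\le\sigma^C\lambda^{-3/4+(1+\eps)/2}\le\lambda^{-3\eps},\qquad|z|\le\sigma^C\lambda^{-3\eps+\eps/4}\le\lambda^{-2\eps}.
\]
This is impossible at $\tau=0$, because $H^\lambda$ is supported in $\{r\ge1/T\}$.
\end{proof}

\subsection{Gradient bounds}
Put $N_k(s)=\log\big(e+L_k\|\nabla\xi_k(s)\|_{L^\infty}/h_k\big)$.

\begin{lemma}\label{lem:grad}
There is $N_*\ge T$, independent of $n$ and $k$, such that $N_k\le N_*$ while level $k$ is awake. If level $k$ falls asleep at time $\theta_m$, and $s\in[\theta_i,\theta_{i-1}]$ with $i\le m$, then
\begin{equation}\label{eq:Nk}
N_k(s)\le2N_*+(\tfrac12+\eps)(m-i+1)T .
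\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:grad}, the rate of growth of $\log|\nabla\xi_k|$ along a trajectory is at most
\begin{equation}\label{eq:rate}
\max\{\p_z\phi,\,-2\p_z\phi\}+C|\p_r\phi|+Cr|\nabla^2\phi|,\qquad\phi=\phi[\xi].
\end{equation}
We estimate this quantity on $\supp\xi_k$. Let $l<k$ be an awake level. Lemmas~\ref{lem:sep} and \ref{lem:pot}(c) give
\begin{equation}\label{eq:coarse}
r|\nabla^2\phi[\xi_l]|\lesssim RL_{l+1}\,h_l\log\beta\lesssim S_l\lambda^{-2\eps}.
\end{equation}

\runinhead{Step 1: The waking period.}
The levels $l\le k$ contribute $O(S_k)$ to $|\nabla\phi|$. The levels $l<k$ are covered by \eqref{eq:coarse}. Level $k$ itself satisfies $r|\nabla^2\phi[\xi_k]|\lesssim RS_k(N_k+\log R)$. By Lemmas~\ref{lem:sep} and \ref{lem:pot}(c), the levels $l>k$ contribute at most
\[
C\sum_{l>k}S_lR^4\Big(\frac{L_l}{\lambda^\eps L_{k+1}}\Big)^3\lesssim S_k
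\]
to \eqref{eq:rate}. So the rate is $\lesssim RS_k(N_k+\log R)$, on an interval of length at most $M\sigma(\log\sigma)/S_k$. Gronwall's inequality gives $N_*$.

\runinhead{Step 2: The sleeping period.}
We argue by continuity, assuming \eqref{eq:Nk} for all sleeping levels. Let $s\in[\theta_i,\theta_{i-1}]$. By \eqref{eq:sleepfield} and Lemma~\ref{lem:vortex}, the first two terms of \eqref{eq:rate} have integral at most
\[
\tfrac12\big(1+\tfrac\eps4\big)T+\tfrac\eps4T+C\log\sigma\le\big(\tfrac12+\eps\big)T-1
\]
over this interval. By \eqref{eq:coarse}, the awake levels contribute $o(1)$ to the integral of the last term.

For a sleeping level $l$, let $\rho_l$ be the radius in (BA3). By Lemma~\ref{lem:pot}(c), this level contributes at most $Ch_l\min\{\rho_k,\rho_l\}N_l$ to the last term. For $l<k$ we use $\rho_k$ and $h_l\le\lambda^{-3\eps(k-l)}h_k$. For $l\ge k$ we use $\rho_l$. Both sums converge geometrically, and their total is
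\[
\lesssim\sigma^{m-7}\lambda^{-(m-i)/3}\big(N_*+(m-i+1)T\big).
\]
We multiply by $\theta_{i-1}=M\sigma^{1-i}\log\sigma$ and sum over $i\le m$. The result is $O(\sigma^{-5}N_*)$, which is less than $N_*/2$. This improves \eqref{eq:Nk}, with $\frac32N_*$ in place of $2N_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\runinhead{Step 1: The H\"older norm.}
The vorticity of level $k$ is the vector field $\boldsymbol\omega_k=\xi_k\,(-x_2,x_1,0)$. Suppose that this level falls asleep at time $\theta_m$, and let $s\in[\theta_i,\theta_{i-1}]$ with $i\le m$. By \eqref{eq:radius} and \eqref{eq:Nk},
\[
\|\boldsymbol\omega_k\|_{L^\infty}\le C_\lambda h_kL_k\lambda^{-(1-\eps)(m-i)/2},\qquad
\|\nabla\boldsymbol\omega_k\|_{L^\infty}\le C_\lambda h_k\lambda^{3\eps(m-i)/2}.
\]
We interpolate, and use $h_kL_k^{1-\alpha}\le C_\lambda(\sigma\beta^\alpha)^m$. This gives
\[
\|\boldsymbol\omega_k(s)\|_{C^\alpha}\le C_\lambda(\sigma\beta^\alpha)^i\Big(\sigma\beta^\alpha\lambda^{-\frac{1-\alpha}2+\eps}\Big)^{m-i}.
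\]
By \eqref{eq:budget}, the last ratio is less than $\frac12$ for large $\lambda$. The finitely many awake levels have bounded Lipschitz norms. So the total vorticity is bounded in $C^\alpha$ on $[s_1,T]$, for each $s_1>0$, uniformly in $n$.

\runinhead{Step 2: The limit of infinite depth.}
On $[0,T]$ we have $\|u[\xi_k]\|_{L^\infty}\lesssim R^2S_kL_k$, and this is summable in $k$. Hence the velocities are uniformly bounded, and all supports lie in a fixed ball. For each $k$, Lemma~\ref{lem:grad} and the transport equation bound $\xi_k$ in $\operatorname{Lip}([0,T]\times\R^3)$, uniformly in $n$.

We pass to a subsequence along which every shift converges and every $\xi_k$ converges uniformly. The velocities then converge uniformly on $[0,T]\times\R^3$ to a continuous field $\mathbf v$. For $s>0$, this field is a $C^{1,\alpha}$ solution of the Euler equations. Its vorticity is compactly supported, so its energy is finite. Put
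\[
u(\cdot,t)=-\mathbf v(\cdot,T-t),\qquad0\le t<T .
\]
Then $u$ is the classical solution with datum $u_0=-\mathbf v(\cdot,T)\in\mathcal X_\alpha$, and its scalar $\xi$ is nonpositive. As $t\uparrow T$ it converges uniformly to
\[
u^*=-\sum_vu[\xi_v(0)],
\]
where the sum runs over the infinite tree.

\runinhead{Step 3: The singular set.}
Since $E$ is closed, the supports of the $\xi_v(0)$ accumulate exactly on $E$. So $u^*$ is smooth outside $E$. At time $s$, level $k$ lies within $C_\lambda(L_k+s)$ of $E$. Thus, for small $s$, a fixed neighborhood of a point outside $E$ meets only finitely many levels, and each of them has uniformly Lipschitz vorticity. The remaining vorticity is bounded in $L^1$. Hence $\nabla u$ stays bounded near that point.

Now let $x\in E$. For every $j$, the meridional half-disc of radius $4\beta^{-j}$ centered at $x$ contains the support of a vortex at level $2j$. All $\xi_v(0)$ are nonnegative. By Stokes' theorem, the circulation of $u^*$ around the half-disc has absolute value at least
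\[
\iint r\,\xi_v(0)\,dr\,dz\gtrsim\sigma^j\beta^{-2j},
\]
where $v$ is that vortex. If $u^*$ were Lipschitz at $x$, this circulation would be $O(\beta^{-2j})$ as $j\to\infty$. So $u^*$ is not Lipschitz at $x$.

In particular, the solution cannot be continued classically to time $T$. Therefore $T^*=T$ and $\Sigma(u_0)=E$. \qed

\end{document}
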